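\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\can}{g_{\rm can}}

\begin{document}

\begin{center}
{\large\bf Critical Behaviour of Asymptotically Flat Ricci Flows}\\[8pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract}\end{center}
\noindent We study the border between immortality and neckpinching for rotationally symmetric, asymptotically flat Ricci flows on $\Rbb^n$, $n\ge3$, and prove that it exhibits the critical phenomena known from gravitational collapse. For initial data with one neck, the border is a $C^1$ hypersurface $\{\ep=0\}$ in every transversal family, and all flows on it form the same degenerate singularity. For $\ep>0$ the flow is immortal, and the largest curvature it ever attains is asymptotic to a constant times $\ep^{-2}$. For $\ep<0$ it pinches off a bubble whose radius is asymptotic to a constant times $|\ep|^{3/4}$. These exponents depend neither on the family nor on the dimension. This answers, for such data, a question of Oliynyk and Woolgar.

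\section{Introduction}

The Ricci flow
\begin{equation}
\frac{\partial g_{ij}}{\partial t}=-2R_{ij}
\end{equation}
can treat a rotationally symmetric, asymptotically flat metric on $\Rbb^n$ in two very different ways. Oliynyk and Woolgar \cite{OW} proved that if the metric contains no minimal hypersphere, then the flow is immortal and converges to Euclidean space. A sufficiently thin neck, on the other hand, pinches in finite time \cite{AK,DG}. They asked for a precise criterion separating these outcomes, and whether the flows on the border have universal features like those of critical collapse in general relativity.

Three such features were discovered numerically by Choptuik \cite{Ch}. The threshold of black hole formation has codimension one. All solutions on it approach the same critical solution. Near it, the mass of the black hole is a universal power of the distance to the threshold; the same is true, on the other side, of the largest curvature attained \cite{GD}. Garfinkle and Isenberg \cite{GI} found special threshold behaviour in numerical Ricci flows on $S^3$ and asked whether it is universal (see also \cite{HS}). In this paper we prove that asymptotically flat Ricci flow has all three features.

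Fix $n\ge3$ and $\nu\in(0,1)$, and put $m=n-2$. Let $\Xc$ be the space of smooth rotationally symmetric metrics on $\Rbb^n$ with $\partial^j(g_{ik}-\delta_{ik})=O(|x|^{-\nu-j})$ for every $j$, with the topology of the corresponding weighted norms. We write these metrics as $ds^2+\psi^2\can$, so that the minimal hyperspheres are the critical points of $\psi$. A metric with one neck has two of them, the neck itself and the bump inside it. Let $[0,T)$ be the maximal interval of existence of the flow. We divide $\Xc$ into three sets:
\begin{itemize}
\item[$\Ic$:] $T=\infty$;
\item[$\Nc$:] $T<\infty$, and the curvature stays bounded at the origin;
\item[$\Cc$:] $T<\infty$, and the curvature blows up at the origin.
\end{itemize}
We call the flows in $\Cc$ \emph{critical}. Our main theorem is the following, where $\sim$ means that the ratio tends to $1$.

\begin{thm}\label{main}
Let $\hat g\in\Xc$ contain at most two minimal hyperspheres and lie on the boundary of $\Ic$.
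\begin{itemize}
\item[(i)] The flow of $\hat g$ is critical. Rescaled at the origin, it converges to the Bryant soliton, and for some $a>0$
\[
R(0,t)\sim m^2a^{-2/3}\bigl(3m(T-t)\bigr)^{-4/3}\quad\text{as }t\to T.
\]
\item[(ii)] There is a nonzero linear functional $\Ec$ on the variations of $\hat g$ with the following property. Let $g_\lambda\in\Xc$, $\lambda\in\Rbb^l$, be a smooth family with $g_0=\hat g$, on whose tangent space at $0$ the functional $\Ec$ does not vanish identically. Then there is a $C^1$ function $\ep(\lambda)$ near $0$, with $\ep(0)=0$ and $d\ep(0)=\Ec$, such that $g_\lambda$ lies in $\Ic$, $\Cc$ or $\Nc$ according as $\ep(\lambda)$ is positive, zero or negative.
\item[(iii)] As $\lambda\to0$ with $\ep(\lambda)>0$, the flow of $g_\lambda$ satisfies
\[
\sup_{\Rbb^n\times[0,\infty)}R\ \sim\ \frac{m^2}{\ep^{2}},\qquad \psi_{\rm last}\sim\Bigl(\frac{m\ep}{a}\Bigr)^{1/2},
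\]
where $\psi_{\rm last}$ is the radius at which its minimal hyperspheres merge and disappear.
\item[(iv)] As $\lambda\to0$ with $\ep(\lambda)<0$, the flow of $g_\lambda$ pinches off a bubble around the origin, whose largest radius at the singular time is
\[
\psi_{\rm bubble}\sim\sqrt{8/3}\;a^{-1/4}\,|\ep|^{3/4}.
\]
\end{itemize}
\end{thm}

The Brown--York mass of a minimal hypersphere is a constant times $\psi^{n-2}$. So (iv) is a mass scaling law, with exponent $\frac34(n-2)$, for the region that is lost in the neckpinch. For a self-similar critical solution, dimensional analysis would tie the exponents in (iii) and (iv) together. Here the critical flow is not self-similar, and three different lengths appear, of orders $|\ep|$, $|\ep|^{3/4}$ and $|\ep|^{1/2}$.

To prove Theorem \ref{main} we must first identify the critical flows. We do this for any number of necks.

\begin{thm}\label{tri}
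The sets $\Ic$ and $\Nc$ are open, so that $\partial\Ic\subset\Cc$. Moreover:
\begin{itemize}
\item[(i)] A flow in $\Ic$ loses its minimal hyperspheres in finite time and converges to Euclidean space.
\item[(ii)] A flow in $\Nc$ has a Type I singularity, all of whose blow-up limits are cylinders.
\item[(iii)] A flow in $\Cc$, rescaled at the origin, converges to the Bryant soliton. There are $a>0$ and an odd integer $k\ge3$, with $k-1$ at most the initial number of minimal hyperspheres, such that
\[
R(0,t)\sim m^2a^{-2/k}\bigl(km(T-t)\bigr)^{-2+2/k}.
\]
\end{itemize}
\end{thm}

The closest earlier work concerns rotationally symmetric flows on $S^n$. Gu and Zhu \cite{GZ} showed that a Type II singularity occurs somewhere in a suitable family of dumbbells. Angenent, Isenberg and Knopf \cite{AIK} constructed particular solutions with each of the rates $(T-t)^{-2+2/k}$, and the Hermite profiles that we obtain are theirs. Buttsworth, Hallgren and Zhang \cite{BHZ} proved the general upper bound $C(T-t)^{-2}$. For mean curvature flow, degenerate neckpinches were found in \cite{AAG,AV}, and it has recently been shown how to perturb them away \cite{Sz,DHS}. We know of no earlier proof, for Ricci flow, of the structure of the threshold or of a scaling law near it. Rotational symmetry is assumed throughout, for the perturbations as well. The hypothesis of one neck enters only through the fact that the critical flow has exactly two minimal hyperspheres at late times.

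The argument is organized around the function $q=\psi\psi_s$. On a thin neck it nearly solves the one-dimensional heat equation, and on a Bryant cap it measures the reciprocal of the speed of the tip. Section 2 collects known facts and proves the soft parts of Theorem \ref{tri}. Section 3 gives a comparison principle for $q$ that holds all the way to the cap. In Section 4 we show that on a critical flow $q$ is asymptotic to a caloric polynomial, which for one neck is $a(s^2+2(t-T))$. The use of the zero number to restrict Type II rates is familiar from the semilinear heat equation \cite{Mi}; we use it through a Harnack inequality for sign-changing solutions, proved in the appendix. In Section 5 we construct $\Ec$ from the linearized flow. In Section 6 we show that a perturbation adds the constant $\ep$ to the caloric polynomial, and we deduce Theorem \ref{main}.

\section{Rotationally Symmetric Flows}

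\subsection{The Equations and the Zero Number}

A flow starting in $\Xc$ remains in $\Xc$, and its curvature is unbounded if $T<\infty$ \cite{OW}. By the DeTurck trick it depends smoothly on the initial data on compact time intervals. We label the orbits by $x\in[0,\infty)$. Time derivatives are taken at fixed $x$ unless we say otherwise, and $\partial_s$ is the unit outward radial derivative. Put
\[
p=\psi_s,\qquad q=\psi p,\qquad K=-\frac{\psi_{ss}}{\psi},\qquad L=\frac{1-p^2}{\psi^2}.
\]
Here $K$ and $L$ are the sectional curvatures, and $R=(m+1)(2K+mL)$. The flow equations are
\begin{equation}\label{flow}
\psi_t=\psi_{ss}-\frac{m(1-p^2)}{\psi},\qquad \partial_t(ds)=-(m+1)K\,ds,\qquad
p_t=p_{ss}+(m-1)\frac p\psi\,p_s+mLp .
\end{equation}

We use the following form of Sturm's theorem.

\begin{thm}[Angenent \cite{An}]\label{sturm}
Let $u\not\equiv0$ solve a linear parabolic equation with smooth coefficients on a compact rectangle in the $(x,t)$-plane. Suppose that on each lateral side $u$ vanishes either nowhere or identically. For $t>t'$, the number of interior zeros of $u(\cdot,t)$, counted with multiplicity, is finite and at most the number of sign changes of $u(\cdot,t')$. The number of zeros drops strictly across any time at which $u=u_x=0$ at some point, interior or lateral.
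\end{thm}

Since $p\to1$ at the origin and at infinity, this applies to $p$. Thus the number of minimal hyperspheres is finite for $t>0$ and does not increase. For $t$ near $T$ it is constant, and the zeros of $p$ are then simple and move along smooth curves.

\subsection{Regions of High Curvature}

\begin{prop}\label{can}
Consider a sequence of flows whose initial data lie in a compact subset of $\Xc$, and points $(x_i,t_i)$ in them with $|\Rm|(x_i,t_i)\to\infty$. After rescaling by the curvature, a subsequence converges smoothly and equivariantly, backward in time, to the shrinking round cylinder or to the Bryant soliton. In the second case the origin converges to the tip.
\end{prop}

This is Perelman's canonical neighbourhood theorem \cite[12.1]{Pe}, in the rotationally symmetric form of \cite[Proposition 4.3]{GZ} and \cite[Section 3]{BHZ}, together with the classification of rotationally symmetric $\kappa$-solutions \cite{Br,LZ}. The first three references treat compact manifolds. Compactness is used there only to obtain Hamilton--Ivey pinching and noncollapsing. Both hold for our flows, uniformly for all time: see \cite{Zh} for the first and \cite[Section 2]{BHZ} for the second. Compact limits cannot occur on $\Rbb^n$.

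Normalize the Bryant soliton so that $R=1$ at the tip, where $R$ is largest. Away from the tip it has $p_s<0$ and $p_t>0$. At infinity $p\to0$, and the known expansion \cite{Bry,ACK} gives
\[
q=m+O(p^2),\qquad \psi\psi_{ss}=-p^2+O(p^4).
\]
Fix a small $\delta>0$ and a compact set of initial data. By Proposition \ref{can} there is a large $R_0$ such that $|\Rm|\le C\max\{R,R_0\}$ and the statements below hold. We say that a point has \emph{high curvature} if $R\ge R_0$ there. The constants depend only on $n$.
\begin{itemize}
\item[(H1)] At points of high curvature, $\psi^2R\le C$ and $|R_t|\le CR^2$.
\item[(H2)] At points of high curvature with $|p|\le\delta$ we have $|\psi\psi_{ss}|\le2\delta^2$. Hence $(\psi^2)_t=-2m+O(\delta^2)$ lies in $[-3m,-m]$.
\item[(H3)] When $R(0,t)\ge R_0/2$, the function $p$ decreases from $1$ to $\delta$ on an interval $[0,x_\delta(t)]$, which we call the \emph{cap}. The curve $x_\delta(t)$ is smooth and strictly increasing, $R\le(1+\delta)R(0,t)$ on the cap, and
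\begin{equation}\label{cap}
\psi\psi_{ss}=-\delta^2+O(\delta^4),\qquad q=m\,R(0,t)^{-1/2}\bigl(1+O(\delta^2)\bigr)\qquad\text{at }x=x_\delta(t).
\end{equation}
Every point of high curvature with $|p|\ge\delta$ lies in a cap.
\item[(H4)] $R_t(0,t)=o(R(0,t)^2)$ as $R(0,t)\to\infty$.
\end{itemize}

By (H1), the function $1/\max\{R,R_0\}$ is uniformly Lipschitz in $t$, and $|(\psi^2)_t|\le C(R_0)(1+\psi^2)$. If $T<\infty$, it follows that $1/\max\{R,R_0\}$ and $\psi$ extend continuously to $t=T$. The \emph{singular set} $S=\{x:R(x,t)\to\infty\}$ is nonempty and compact, and $\psi\to0$ uniformly on it. Off $S$ the flow extends smoothly to $t=T$, and $\psi(x,T)>0$ for $0<x\notin S$.

\subsection{Immortal Flows and Neckpinches}

\begin{prop}\label{soft}
The sets $\Ic$ and $\Nc$ are open, and statements (i) and (ii) of Theorem \ref{tri} hold. A flow in $\Nc$ has a minimal hypersphere whose radius tends to zero as $t\to T$.
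\end{prop}

\begin{proof}
Suppose that an immortal flow has minimal hyperspheres for all time. At late times the innermost one is a local maximum of $\psi$, and along it $(\psi^2)'\le-2m$ by \eqref{flow}. This is absurd. So $p>0$ everywhere at some time. That is an open condition on the initial data, and by \cite[Theorem 1.1]{OW} it implies immortality and convergence to Euclidean space.

For a flow in $\Nc$, Proposition \ref{can} allows only cylindrical limits. So $R_t\ge cR^2$ where $R$ is large, and hence $R\le C/(T-t)$. Choose $x_0<x_2$ with $x_0>0$ and $S\subset(x_0,x_2)$. The minimum of $\psi$ over $[x_0,x_2]$ tends to zero, and it is eventually attained at an interior point.

Now take a nearby flow at a time close to $T$. There $R(0,t)\le C$, and $\psi\ge c$ at $x_0$ and $x_2$, while $\min_{[x_0,x_2]}\psi^2$ is as small as we like. By (H1), the first two bounds persist, with slightly worse constants, for a definite time. During that time $\min_{[x_0,x_2]}\psi^2$ decreases at rate at least $m$, by (H2). So the nearby flow also lies in $\Nc$.
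\end{proof}

\begin{rem}
Metrics satisfying the hypotheses of Theorem \ref{main} exist. Take a Schwarzschild slice with a very thin throat, and close its inner end by a strictly concave cap of radius about $1$. Then $R\ge0$, and the maximum principles of \cite{AK} give $(\psi^2)_t\le-m$ at the throat and $|(\psi^2)_t|\le C$ everywhere, with $C$ independent of the throat radius. So this metric is not in $\Ic$ (see also \cite{DG}). With $s$ measured from the origin, the warping functions $(1-\lambda)\psi+\lambda s$ join it to the flat metric through metrics with at most two minimal hyperspheres. One of these lies on $\partial\Ic$.
\end{rem}

\section{A Comparison Principle}

In this section we consider a flow for which $[0,x_1]$ has high curvature during a time interval $[t_0,t_2]$. We suppose that a fixed orbit $x_*<x_1$ lies throughout in the region
\[
\Omega=\{(x,t):\ x_\delta(t)\le x\le x_1\}.
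\]
On $\Omega$ we have $|p|\le\delta$. Let $s$ be the signed distance from $x_*$, and let $r(t)=\psi(x_*,t)$. We write $P_b=\partial_t-\partial_s^2-b\,\partial_s$. For a constant $\Lambda$, put
\[
v_\pm=\pm q-\Lambda\psi|p|^3,\qquad W=q\,(1-\Lambda p^2).
\]

\begin{lem}\label{subsol}
There is $\Lambda=\Lambda(n)$ such that the following hold for small $\delta$.
\begin{itemize}
\item[(i)] On $\Omega$ we have $P_bv_\pm\le0$ for some $b$ with $|b|\le C|p|/\psi$, and $\partial_sv_\pm\ge\delta^4$ at $x=x_\delta(t)$.
\item[(ii)] On $\Omega$ we have $P_bW=VW$ for smooth $b$ and $V$ with $|b|\le C|p|/\psi$ and $-Cp^2/\psi^2\le V\le0$.
\item[(iii)] At any point of the flow with $0<|p|\le\delta$ and $\partial_sv_\pm=0$, we have $(\partial_t-\partial_s^2)v_\pm<0$.
\end{itemize}
\end{lem}

\begin{proof}
For $w=\psi G(p)$, equations \eqref{flow} give
\begin{equation}\label{weq}
\psi(w_t-w_{ss})=m(1-p^2)(pG'-G)+(m-3)\,p\,(w_s-pG)-\frac{G''}{G'^2}(w_s-pG)^2 .
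\end{equation}
Take $G=p+\gamma p^3$ with $|\gamma|=\Lambda$. The terms without $w_s$ add up to $p^3\bigl(2m\gamma-(m-3)+O(\Lambda^2\delta^2)\bigr)$. This has the sign of $\gamma p^3$ if $\Lambda$ is large and $\delta$ is then small. On $\Omega$ we have $|w_s|\le C\delta^2$ by (H2), so the other terms have the form $\psi bw_s$ with $|b|\le C|p|/\psi$. At $x_\delta$, \eqref{cap} gives
\[
w_s=pG+\psi\psi_{ss}G'=\delta^4\bigl(-2\gamma+O(1)\bigr),
\]
where the $O(1)$ does not depend on $\Lambda$ when $\Lambda\delta^2\le1$. Finally, $W=w$ with $\gamma=-\Lambda$, and $v_\pm=\pm w$ with $\gamma=\mp\Lambda\,{\rm sgn}\,p$.
\end{proof}

Call $\Phi$ a \emph{barrier} on a subregion of $\Omega$ if $P_b\Phi>0$ whenever $|b|\le C\delta/\psi$, and $\Phi_s<\delta^4$ at $x=x_\delta(t)$. By Lemma \ref{subsol}(i), $v_\pm$ cannot first touch a barrier from below at an interior point or at $x_\delta(t)$. So if $v_\pm<\Phi$ on the rest of the parabolic boundary, then $v_\pm<\Phi$ on the whole subregion. No estimate is needed on the cap.

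We now construct barriers. By \eqref{flow} and (H2),
\[
P_b\psi\le-\frac1{2\psi},\qquad -\frac{2m}{r}\le r'\le-\frac1{2r},
\]
and an integration by parts gives
\begin{equation}\label{st}
s_t=(m+1)\Bigl(\frac p\psi-\frac{p(x_*,t)}{r}+\int_0^s\frac{p^2}{\psi^2}\,ds\Bigr).
\end{equation}
The integral has the sign of $s$, so ${\rm sgn}(s)P_bs\ge-C\delta(1/\psi+1/r)$. Hence $P_b\sqrt{s^2+r^2}\ge-C\delta/\psi-C/r$. For constants $\Gamma$ and $Z_0\ge0$, put
\[
Z=\sqrt{s^2+r^2}-\psi-\Gamma r+Z_0 .
\]
If $\Gamma$ is large, then $P_bZ\ge\Gamma/4r$. Also $|Z_s|\le2$, and $Z_s<0$ at $x_\delta$. Since $\psi\le r+\delta|s|$,
\begin{equation}\label{Zb}
(1-\delta)|s|-(\Gamma+1)r\ \le\ Z-Z_0\ \le\ |s| .
\end{equation}
Given $D\ge1$, we fix $\Gamma=\Gamma(D)\ge16D$. Then $Z^j$ is a barrier on $\{Z\ge r\}$ for $1\le j\le D$.

\begin{lem}\label{growth}
For each $D\ge1$ there are $A$ and $C$ with the following property. Let $t_1\in[t_0,t_2]$. Suppose that $|q|\le\mu(|s|+r)^D$ at the points of $\Omega$ with $t=t_0$, at those with $x=x_1$, and at those with $|s|\le Ar$ and $t\le t_1$. Then
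\[
|q|\le C\mu\bigl(|s|+r(t_1)\bigr)^D\qquad\text{on }\Omega\cap\{t\ge t_1\}.
\]
\end{lem}

\begin{proof}
Take $Z_0=(\Gamma+2)r(t_1)$ and $A=2(\Gamma+2)$. By \eqref{Zb}, the region $\{Z\ge r\}$ contains $\Omega\cap\{t\ge t_1\}$, and $|s|+r\le CZ$ on it. Moreover $Z=r$ only where $|s|\le Ar$ and $t\le t_1$. So the comparison principle gives $v_\pm<C\mu Z^D$ on this region. Now use $\max\{v_+,v_-\}\ge|q|/2$ and \eqref{Zb}.
\end{proof}

\section{The Critical Flows}

\subsection{The Singular Point}

Fix a flow in $\Cc$, and put $\rho=\sqrt{T-t}$. By (H4), $1/R(0,t)=o(\rho^2)$. So $\psi=o(\rho)$ on the cap, for every $\delta$. Let
\[
x_*=\lim_{t\to T}x_\delta(t).
\]
Then $\psi(x,t)\to0$ for $x<x_*$, so $x_*<\infty$ and $[0,x_*]\subset S$. The orbit $x_*$ is never in the cap, so $r^2\ge m\rho^2$ by (H2). It therefore lies outside the cap for any other value of $\delta$ at late times. By symmetry between the two values, $x_*$ does not depend on $\delta$. Consequently $p(x_*,t)\to0$, the parabolic rescalings at $x_*$ converge to the cylinder, and $r^2\sim2m\rho^2$.

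Let $[0,x']$ be the component of $S$ that contains the origin. There are points $x_1\notin S$ to the right of $x'$, and arbitrarily close to it, with $p(x_1,T)>0$. This is because $\psi(\cdot,T)$ vanishes on $S$ and is smooth and positive off it. Choose such an $x_1$, and $t_0$ near $T$, so that $[0,x_1]$ has high curvature and $p(x_1,t)>0$ for $t\ge t_0$. Section 3 now applies. At $x_1$, the function $q$ is bounded and $s\ge(\psi-r)/\delta\ge c>0$. After increasing $t_0$, we may assume that $p$ has exactly $N$ zeros in $\Omega$ at each time, all simple.

Let $y=s/\rho$, $\tau=-\log(T-t)$ and $u(y,\tau)=W$. By Lemma \ref{subsol}(ii),
\begin{equation}\label{ueq}
u_\tau=u_{yy}-\frac y2u_y+\tilde b\,u_y+\tilde Vu,\qquad \tilde b=\rho(b-s_t),\quad \tilde V=\rho^2V,
\end{equation}
and $\tilde b,\tilde V\to0$ in $C^\infty_{\rm loc}$ as $\tau\to\infty$. Put $M(\tau)=\|u(\cdot,\tau)\|_{L^2(-1,1)}>0$. The next lemma is where the finiteness of $N$ is essential. It is proved in Appendix A.

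\begin{lem}\label{harnack}
For every $A\ge1$ there is $C_A$ such that, for all large $\tau$,
\[
|u(y,\tau')|\le C_AM(\tau)\qquad\text{for }|y|\le A,\quad \tau-2\le\tau'\le\tau-1 .
\]
\end{lem}

\begin{lem}\label{poly}
There are $D$ and $C$ such that, for large $\tau$ and $\tau'$,
\begin{align*}
M(\tau')&\le e^{D(\tau-\tau')/2}M(\tau)&&\text{if }\tau'\le\tau-1,\\
|u(y,\tau')|&\le CM(\tau)(1+|y|)^D&&\text{on }\Omega,\text{ if }|\tau'-\tau|\le1 .
\end{align*}
\end{lem}

\begin{proof}
The first inequality follows by iterating Lemma \ref{harnack} with $A=1$. In particular $\mu=M(\tau)e^{D\tau/2}$ is bounded below by a positive constant. Use Lemma \ref{harnack} again, now for a window containing the one in Lemma \ref{growth}. It gives $|q|\le C\mu r^D$ in that window, from a fixed late time up to the time $t_1$ corresponding to $\tau-1$. The other two hypotheses of Lemma \ref{growth} hold because $\mu\ge c$. Its conclusion is the second inequality.
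\end{proof}

\subsection{The Profile}

Let $H_j$ be the monic polynomial of degree $j$ with $H_j''-\frac y2H_j'=-\frac j2H_j$. It has $j$ simple real zeros, and $H_2=y^2-2$.

\begin{prop}\label{profile}
There are $a>0$ and an even integer $d$, with $2\le d\le N$, such that $\rho^{-d}q\to aH_d(y)$ in $C^\infty_{\rm loc}$ as $t\to T$.
\end{prop}

We first show how information on the parabolic window spreads outward. Take $\delta$ small depending on $N$. For $j>1$, define $Z$ with $Z_0=0$ and $\Gamma=\Gamma(j+1)$, and let $Y=|s|+\psi+\Gamma r$. Let $A\ge(\Gamma+1)/\delta$, and let $\Omega'$ be either component of $\Omega\cap\{|s|\ge Ar\}$. On $\Omega'$ we have $Z\ge r$ and
\[
(1-2\delta)|s|\le Z\le|s|\le Y\le(1+2\delta)|s| .
\]

\begin{lem}\label{outer}
Let $c>0$ and $\sigma=\pm1$. The following hold on $\Omega'$ at late times, for some $C$.
\begin{itemize}
\item[(i)] If $\sigma q\le cZ^j$ on the side $|s|=Ar$ at all late times, then $\sigma q-\Lambda\delta^2|q|\le c|s|^j+C|s|^{j+1}$.
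\item[(ii)] If $\sigma q\ge cY^j$ on the side $|s|=Ar$ at all late times, then $\sigma q+\Lambda\delta^2|q|\ge c|s|^j-C|s|^{j+1}$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), compare $v_\sigma$ with the barrier $cZ^j+CZ^{j+1}$. For large $C$ it dominates at the starting time and at $x_1$, since $|s|$ is bounded below there.

For (ii) we need an upper bound on the integral in \eqref{st}. The zeros of $p$ persist until $T$, so $\psi^2\ge m\rho^2\ge r^2/4$ at each of them by (H2). On each of the at most $N+1$ intervals where $\psi$ is monotone, $\int p^2\psi^{-2}ds\le\delta/\min\psi$. Therefore
\[
{\rm sgn}(s)P_bs\le C(N+1)\delta\,(1/\psi+1/r).
\]
It follows that $P_bY\le0$, and so $P_bY^j\le0$. Thus $\Phi=-cY^j+CZ^{j+1}$ satisfies $P_b\Phi>0$. At $x_\delta$ we have $Z_s\le-\frac12$, so
\[
\Phi_s\le cjY^{j-1}-\tfrac12C(Y/2)^j .
\]
Since $j>1$, this is less than $\delta^4$ for large $C$. Hence $\Phi$ is a barrier, and we compare it with $v_{-\sigma}$.
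\end{proof}

\begin{proof}[Proof of Proposition \ref{profile}]
\emph{Step 1: one mode dominates.} We use the argument of \cite{FK,MZ}. Let $\chi$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\omega(\tau)\to\infty$, with $|\omega'|\le\omega$, so slowly that $\tilde b,\tilde V\to0$ uniformly on $|y|\le4\omega$. Put $f=\chi(y/\omega)u$, and let $\|\cdot\|$ be the norm of $L^2(e^{-y^2/4}dy)$. By Lemma \ref{poly} and interior estimates, $\|f\|$ is comparable to $M$, and
\begin{equation}\label{feq}
\bigl\|f_\tau-f_{yy}+\tfrac y2f_y\bigr\|=o(\|f\|).
\end{equation}
Let $F_j$ be the norm of the projection of $f$ onto the span of $H_0,\dots,H_j$, and let $F_j^\perp$ be the norm of the remainder. Then
\[
F_j'\ge-\tfrac j2F_j-o(\|f\|),\qquad (F_j^\perp)'\le-\tfrac{j+1}2F_j^\perp+o(\|f\|).
\]
So at late times the ratio $F_j/F_j^\perp$ increases at a definite rate whenever it lies in a given compact subset of $(0,\infty)$. It therefore tends to $0$ or to $\infty$. If it tended to $0$ for every $j$, then $M$ would decay faster than any exponential, contrary to Lemma \ref{poly}. Let $d$ be the first $j$ for which it tends to $\infty$. Then
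\[
f=f_d(\tau)\bigl(H_d+o(1)\bigr),\qquad f_d'=\bigl(-\tfrac d2+o(1)\bigr)f_d,\qquad |f_d|=\rho^{d+o(1)} .
\]
By Lemma \ref{poly} and interior estimates, $u/f_d\to H_d$ in $C^\infty_{\rm loc}$. Hence $d\le N$. Also $d\ge1$, because $q=\psi p=o(\rho)$ for bounded $y$.

\emph{Step 2: the sign and the parity.} Take $A$ large. On each side $|s|=Ar$, the function $q$ has a fixed sign $\sigma$ at late times, and $\sigma q\ge Y^{d+1/2}$. By Lemma \ref{outer}(ii) there are $c,s_1>0$ such that
\[
\sigma q\ge c|s|^{d+1/2}\qquad\text{on }\Omega'\cap\{|s|\le s_1\}
\]
at late times. Recall that $(\psi^2)_s=2q$, and that $\psi\to0$ on $|s|=Ar$. If $\sigma=-1$ on the right, then $\psi^2$ becomes negative before $s=s_1$, which is impossible. If $\sigma=-1$ on the left, then $x_\delta$ lies beyond $s=-s_1$, because $q>0$ at $x_\delta$. Then $\psi^2$ is bounded below at $s=-s_1$, which contradicts $[0,x_*]\subset S$. So $\sigma=1$ on both sides. Thus $f_d>0$ and $d$ is even.

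\emph{Step 3: the coefficient.} Now $d\ge2$, so $M\le\rho^{7/4}$ at late times. Take $\omega=\rho^{-\vartheta}$ with $\vartheta>0$ small depending on $D$. By Lemma \ref{poly}, $|q|\le\rho^{3/2}$ on $|y|\le4\omega$. There $\psi$ is comparable to $\rho$ and $|p|\le C\rho^{1/2}$; by continuity in $y$, this also shows that the window lies in $\Omega$. By \eqref{st} and Lemma \ref{subsol}, $\tilde b$ and $\tilde V$ are $O(\rho^{1/2})$ on the window. With this cutoff, \eqref{feq} improves to $O(\rho^{1/2}\|f\|)$. Hence $f_d'=(-\frac d2+O(\rho^{1/2}))f_d$, and $\rho^{-d}f_d$ has a positive limit $a$.
\end{proof}

\subsection{Proof of Theorem \ref{tri}}

By Proposition \ref{soft}, only (iii) remains. Convergence to the Bryant soliton follows from Proposition \ref{can}, since the cylinder has no fixed point. Put $k=d+1$. The bound on $k$ follows from $d\le N$ and Theorem \ref{sturm}.

By Proposition \ref{profile}, $q=a|s|^d(1+O(\delta))$ on $s=-Ar$ at late times. Apply both parts of Lemma \ref{outer} with $j=d$. We obtain $s_1>0$ such that
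\[
q=a|s|^d\bigl(1+O(\delta)\bigr)\qquad\text{on }\Omega\cap\{-s_1\le s\le-Ar\}.
\]
Let $\ell(t)$ be the distance from $x_\delta(t)$ to $x_*$. Since $\psi^2$ is positive and tends to zero at $s=-Ar$, the last formula forces $\ell\to0$. Integrate $(\psi^2)_s=2q$ from $-\ell$ to $-Ar$. We have $\psi^2\sim2m\rho^2$ at $s=-Ar$, while $\psi^2(x_\delta)$ and $r^k$ are $o(\rho^2)$. Therefore
\[
a\ell^k=km\rho^2\bigl(1+O(\delta)\bigr),\qquad q(x_\delta(t),t)=a^{1/k}(km\rho^2)^{1-1/k}\bigl(1+O(\delta)\bigr).
\]
By \eqref{cap} this gives the stated rate up to a factor $1+O(\delta)$, and $\delta$ is arbitrary. \qed

\medskip
Propositions \ref{soft} and \ref{profile} have a consequence that we use repeatedly:
\begin{equation}\label{crit}
\text{\emph{if $T<\infty$, the radius of some minimal hypersphere tends to zero as $t\to T$.}}
\end{equation}

\subsection{Uniformity}

Let $\Cc_2$ be the set of critical metrics whose flows have exactly two minimal hyperspheres at late times. For these, $d=2$ and
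\begin{equation}\label{k3}
\rho^{-2}\psi^2\to2m,\qquad \rho^{-2}q\to a(y^2-2)\qquad\text{in }C^\infty_{\rm loc}.
\end{equation}

\begin{prop}\label{unif}
Let $g_i\in\Cc$ converge to $\hat g\in\Cc_2$. Then $g_i\in\Cc_2$ for large $i$, $T_i\to T$, $a_i\to a$, and the convergence in \eqref{k3} is uniform in $i$.
\end{prop}

\begin{proof}
At a fixed time $t$ near $T$, the flow of $g_i$ has exactly two minimal hyperspheres for large $i$. By Proposition \ref{profile} it keeps both until $T_i$, so $g_i\in\Cc_2$. The squared radius of the inner one is $O(T-t)$ and decreases at rate at least $2m$. This gives $\limsup T_i\le T$, and $\liminf T_i\ge T$ by continuous dependence.

By (H1) and Shi's estimates near $x_1$, the same $x_1$ and $t_0$ serve for all large $i$. On $[0,x_*^i]$ we have $1/R\le C(T_i-t)$, and for every $\delta$ the orbit $x_*^i$ lies outside the cap once the origin has high curvature. So the convergence to the cylinder at $x_*^i$ is uniform in $i$. At a fixed time, $M_i$ is bounded below by continuous dependence. Lemmas \ref{harnack} and \ref{poly} and the estimate \eqref{feq} use nothing else, so they hold uniformly.

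By Lemma \ref{poly}, any limit of $u_i(\cdot,\tau_i+\cdot)/M_i(\tau_i)$ with $\tau_i\to\infty$ comes from an ancient solution of the heat equation of polynomial growth. It is therefore a polynomial. It changes sign at most twice at every time, so its degree is at most $2$. Thus $F_2^\perp/F_2\to0$ uniformly. Also $F_1/F_1^\perp\to0$ uniformly: once this ratio exceeds a given positive number at a late enough time, it stays above that number, which would contradict $d=2$. So Steps 1 and 3 above are uniform. Finally, $-2a_i\rho^2$ is the minimum of $q$ to leading order, and at a fixed time this minimum depends continuously on the data. Hence $a_i\to a$.
\end{proof}

\section{The Linearized Flow}

Let $g_\lambda(t)$ be a smooth one-parameter family of flows. By the DeTurck trick,
\begin{equation}\label{gauge}
\partial_\lambda g=h+\mathcal L_Xg,\qquad \partial_th=\Delta_Lh,\qquad \partial_tX=-{\rm div}\,h+\tfrac12\nabla{\rm tr}\,h,
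\end{equation}
where $\Delta_L$ is the Lichnerowicz Laplacian, $h(0)=\partial_\lambda g(0)$ and $X(0)=0$. Write
\[
h=\alpha\,ds^2+\beta\,\can,\qquad B=\beta/\psi^2 .
\]
The equation for $h$ reads
\begin{align}
\alpha_t&=\Delta\alpha-2(m+1)\frac{p^2}{\psi^2}(\alpha-B)+2(m+1)KB,\label{al}\\
B_t&=\Delta B+2\frac{p^2}{\psi^2}(\alpha-B)+2K\alpha+2mLB,\notag
\end{align}
where $\Delta=\partial_s^2+(m+1)(p/\psi)\partial_s$. In terms of $\beta$, the second equation becomes
\begin{equation}\label{be}
\beta_t=\beta_{ss}+(m-3)\frac p\psi\,\beta_s-2(m-1)\frac{p^2}{\psi^2}\beta+2(p^2+\psi^2K)\alpha .
\end{equation}
The terms $L\beta$ and $K\beta$ have cancelled, and this is what makes $\beta$ and $\beta_s$ converge at the singularity.

We also need the Anderson--Chow estimate \cite{AC}, in the rotationally symmetric form found in \cite{BHZ}. The expression $|\Ric|^2|h|^2-R\,\Rm(h,h)$ is a quadratic form in $(\alpha,B)$. Its diagonal coefficients are nonnegative and its determinant is $m^2(m+1)^3K^2(L-K)^2$, so it is nonnegative. Choose $C_0$ with $R+C_0\ge1$. Since $|\Rm|\le C\max\{R,R_0\}$, we get
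\[
\Rm(h,h)\le\Bigl(\frac{|\Ric|^2}{R+C_0}+C\Bigr)|h|^2 .
\]
The maximum principle for $|h|^2/(R+C_0)^2$ then gives
\begin{equation}\label{ac}
\sup\frac{|h|}{R+C_0}\Big|_t\le e^{C(t-t')}\sup\frac{|h|}{R+C_0}\Big|_{t'}\qquad(t\ge t').
\end{equation}

In the next lemma $T$ is a reference time, which need not be the singular time of the flow. As before, $\rho=\sqrt{T-t}$ and $y=s/\rho$. We are in the setting of Section 3 on an interval $[t_0,t_2]$ with $t_2<T$, and we assume that
\begin{equation}\label{tube}
C_1^{-1}\rho\le r\le C_1\rho,\qquad |q|\le C_1(|s|+\rho)^2\quad\text{on }\Omega .
\end{equation}
By Lemma \ref{growth}, this holds up to the singular time for a flow in $\Cc_2$.

\begin{lem}\label{lin}
Assume \eqref{tube}, and let $|h(0)|\le1$ and $A\ge1$. On the window $|y|\le A$, the functions $\beta$ and $\beta_s$ are bounded, and for $t'\le t$
\begin{equation}\label{hold}
|\beta(s,t)-\beta(s',t')|+|\beta_s(s,t)-\beta_s(s',t')|\le C\rho(t')^{1/2}.
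\end{equation}
Regard $\psi$ and $q$ as functions of $\lambda$, $t$ and the distance $s$ from $x_*$. Then, on the same window,
\begin{equation}\label{var}
\partial_\lambda\psi^2=\beta+O(\rho^{1/2}),\qquad \partial_\lambda q=\tfrac12\beta_s+O(\rho^{1/2}).
\end{equation}
The constants depend on $A$, $C_1$, $R_0$, $C_0$ and on bounds for the flow up to a fixed time before $T$. They do not depend on $t_2$.
\end{lem}

\begin{proof}
We may start at a time when $\rho$ is small, since before then standard linear estimates apply. Put $\omega=\rho^{-1/10}$. On $|y|\le20\omega$, \eqref{tube} gives $|q|\le C\rho^2\omega^2$. Hence $\psi^2=r^2+O(\rho^3\omega^3)$ is comparable to $\rho^2$, and this window lies in $\Omega$. Apply interior estimates at scale $\rho$ to the equation for $q$, which is \eqref{weq} with $G=p$. Together with \eqref{st}, this gives on $|y|\le16\omega$
\[
|p|+|q_s|+\psi^2|K|\le C\rho\omega^2,\qquad |s_t|\le C\omega^2 .
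\]
By \eqref{ac} and interior estimates, on the same window
\[
|\alpha|\le C\rho^{-2},\quad|\alpha_s|\le C\rho^{-3},\quad|\beta|\le C,\quad|\beta_s|\le C\rho^{-1}.
\]

Write \eqref{al} and \eqref{be} as heat equations $f_t-f_{ss}=E$, with the time derivative taken at fixed $s$, and multiply $f$ by a cutoff in $y/\omega$. Consider the solution on a window half as wide. The terms containing derivatives of the cutoff are supported at distance at least $c\rho'\omega'$ from it, where primes refer to the time of the source. Their contributions carry a factor $e^{-c\omega'^2}$, so they are bounded with all derivatives. By Duhamel's formula, a source of size $\rho^{-\gamma}$ contributes $O(\rho^{2-\gamma})$ to $f$ if $\gamma>2$, and $O(\rho^{1-\gamma})$ to $f_s$ if $\gamma>1$.

The source is $O(\omega^2\rho^{-3})$ in \eqref{al} and $O(\omega^2\rho^{-1})$ in \eqref{be}. So on $|y|\le8\omega$,
\begin{equation}\label{imp}
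|\alpha|\le C\omega^2\rho^{-1},\qquad|\alpha_s|\le C\omega^2\rho^{-2},\qquad|\beta_s|\le C\omega^2 .
\end{equation}
With these bounds the source in \eqref{be} is $O(\omega^4)=O((T-t)^{-1/5})$, which is bounded in $L^4_tL^\infty_s$. Duhamel's formula now shows that $\beta$ and $\beta_s$ are bounded and parabolically H\"older continuous with exponent $\frac12$. This proves \eqref{hold}.

Write $X=\xi\partial_s$. By \eqref{gauge} and \eqref{imp}, at $x_*$ we have $|\xi_t+(m+1)K\xi|\le C\omega^2\rho^{-2}$. Since $|K|\le C\omega^2\rho^{-1}$ is integrable in time, $|\xi(x_*,t)|\le C\omega^2$. At fixed $x$, the variation of $\psi^2$ is $\beta+2q\xi$, and that of $s$ is $\frac12\int_0^s\alpha\,ds+\xi-\xi(x_*)$. So at fixed $s$,
\[
\partial_\lambda\psi^2=\beta+2q\Bigl(\xi(x_*,t)-\frac12\int_0^s\alpha\,ds\Bigr).
\]
On $|y|\le A$, the last term and its $s$-derivative are $O(\rho\omega^4)=O(\rho^{3/5})$. This proves \eqref{var}.
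\end{proof}

For $\hat g\in\Cc_2$ and a bounded variation $h(0)$, Lemma \ref{lin} allows us to define
\begin{equation}\label{Edef}
\Ec_0=\lim_{t\to T}\beta(x_*,t),\qquad \Ec_1=\lim_{t\to T}\tfrac12\beta_s(x_*,t),\qquad \Ec=\Ec_1+\frac am\,\Ec_0 .
\end{equation}
The second term in $\Ec$ removes the effect of a shift of the singular time.

\begin{prop}\label{nonzero}
$\Ec\ne0$ for some smooth, compactly supported, rotationally symmetric variation of $\hat g$.
\end{prop}

\begin{proof}
First start the linearized flow at a time $t'$ near $T$, with $\alpha=0$ and $\beta=y\chi(y)$, where $\chi\ge0$ is an even cutoff. By \eqref{ac}, $|h|\le C(R+C_0)$ afterwards, with $C$ independent of $t'$. Repeat the proof of Lemma \ref{lin} from time $t'$. It gives $|\alpha|\le C\omega^2/\rho$ and $|\beta_s|\le C(1/\rho'+\omega^2)$. So the source in \eqref{be} is $O(\omega^2/\rho'+\omega^4)$, and it contributes $O(\omega'^2)=o(1/\rho')$ to $\beta_s$. The free heat evolution of $y\chi(y)$ contributes $c/\rho'$ to $\beta_s$ at $s=0$, $t=T$, where $c>0$ does not depend on $t'$. Since $\beta=O(1)$, we get $\Ec\ne0$ when $t'$ is close to $T$.

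Fix such a $t'$. By Lemma \ref{lin} and parabolic smoothing, $\Ec$ is a bounded functional of $h(t')\in L^2$, and we have just seen that it is nonzero. The map $h(0)\mapsto h(t')$ has dense range in the rotationally symmetric $L^2$ tensors, because its adjoint is injective by backward uniqueness \cite{LM}. So $\Ec$ is a nonzero bounded functional of $h(0)\in L^2$. Smooth compactly supported tensors are dense in $L^2$.
\end{proof}

\section{Near-Critical Flows}

\subsection{Crossing the Threshold}

Let $g_\lambda$, $\lambda\in\Rbb^l$, be a smooth family with $g_0\in\Cc_2$. We regard the functionals \eqref{Edef} of $g_0$ as functionals on $\Rbb^l$.

\begin{prop}\label{cross}
Let $\lambda_i\to0$ with $g_{\lambda_i}\in\Cc$. Let $\eta_i\to0$ be positive numbers, and let $e_i\to e$ in $\Rbb^l$, where $E:=\Ec(e)\ne0$. Put $\ep=\eta_iE$. For large $i$, the metric $g_{\lambda_i+\eta_ie_i}$ lies in $\Ic$ if $E>0$ and in $\Nc$ if $E<0$. Its flow satisfies the asymptotic formulas of Theorem \ref{main}(iii) or (iv), respectively, as $i\to\infty$.
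\end{prop}

\begin{proof}
We suppress the index $i$. Bars denote the critical flow of $g_{\lambda_i}$, and $T$, $\rho$ and $x_*$ belong to that flow. In each flow, $s$ is the distance from $x_*$. Put $E_0=\Ec_0(e)$ and $E_1=\Ec_1(e)$.

Fix $\delta$, and choose $x_1$ as in Section 4.1 for $g_0$. Let $\kappa_0=\min\{a,1\}/10$. Choose $A_0\ge2$ so that $|y|\le A_0$ contains the window of Lemma \ref{growth} for $D=2$ whenever $r^2\le3m\rho^2$. By Proposition \ref{unif} we can choose $t_0$ such that, for large $i$,
\[
|\bar\psi^2-2m\rho^2|+|\bar q-a(s^2-2\rho^2)|\le\kappa_0\rho^2\qquad\text{for }|y|\le A_0,\ t\ge t_0 .
\]
By (H1), we may also assume the following for all flows close to $g_0$, as long as they exist during $[t_0,2T-t_0]$: the interval $[0,x_1]$ has high curvature, and $\psi(x_1,t)$ is bounded above and below. These flows have exactly two minimal hyperspheres at $t_0$, and at most two afterwards.

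\emph{Step 1: the linear regime.} Let $\theta>0$ be small, with $\theta<a/|E|$. Consider the flows with parameters $\lambda_i+\eta'e_i$, $0\le\eta'\le\eta$. We claim that they all exist up to time $T-\eta/\theta$, and that from $t_0$ until then
\begin{equation}\label{boot}
|\psi^2-\bar\psi^2|+|q-\bar q|\le\kappa_0\rho^2\qquad\text{for }|y|\le A_0 .
\end{equation}
This holds with strict inequality up to any fixed time before the singular time of $g_0$, for large $i$. Suppose it holds up to some time $t\le T-\eta/\theta$. Then $q>0$ at $y=\pm2$ and $q<0$ at $y=0$. So both minimal hyperspheres lie in $|y|<2$ and have radius comparable to $\rho$. By \eqref{crit}, the flows extend past $t$. Lemma \ref{growth} gives \eqref{tube}, with $C_1$ independent of $\theta$ and $i$. Integrating \eqref{var} in $\eta'$, we find that the left side of \eqref{boot} is at most $C\eta\le C\theta\rho^2$. For small $\theta$ this improves \eqref{boot}, and the claim follows.

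At a fixed time $t'$, the functions $\beta$ and $\beta_s$ of these flows converge to those of $g_0$ as $i\to\infty$. Moreover $x_*$ lies between the two minimal hyperspheres, hence in the window $|y|\le2$ of $g_0$. So \eqref{hold} and \eqref{var} show that, on any window $|y|\le A$ and for $t\le T-\eta/\theta$,
\begin{equation}\label{diff}
\psi^2-\bar\psi^2=\eta\bigl(E_0+o(1)\bigr),\qquad q-\bar q=\eta\bigl(E_1+o(1)\bigr)
\end{equation}
as $i\to\infty$ and $\rho\to0$. The same argument shows that the functional \eqref{Edef} of $g_{\lambda_i}$ converges to that of $g_0$.

\emph{Step 2: the caloric regime.} From now on $\eta'=\eta$. Put $s=\sqrt\eta\,\hat s$, $t=T+\eta\hat t$ and $\hat t_*=E_0/2m$. We claim that, locally smoothly on $-1/\theta\le\hat t<\hat t_*$,
\begin{equation}\label{Q}
\frac{\psi^2}{\eta}\to2m(\hat t_*-\hat t\,),\qquad \frac q\eta\to Q:=a\hat s^2+2a(\hat t-\hat t_*)+E .
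\end{equation}
For $\hat t\le-1/\theta$ this is \eqref{diff} combined with Proposition \ref{unif}, because $E=E_1+2a\hat t_*$. Note that $-1/\theta<\hat t_*$ by \eqref{boot}. Afterwards, as long as the flow exists and $x_*\in\Omega$, Lemma \ref{growth} gives
\begin{equation}\label{quad}
|q|\le C(s^2+\eta)\qquad\text{on }\Omega .
\end{equation}
So for bounded $\hat s$, and while $r^2\ge c\eta$, we have $p=O(\sqrt\eta)$. The rescaled flow then converges to the cylinder, and $(r^2)'=-2m+o(1)$. Any limit of $q/\eta$ is a solution of the heat equation of quadratic growth, so it equals $Q$. Since $Q>0$ for large $|\hat s|$, the minimal hyperspheres stay in a bounded range of $\hat s$. By \eqref{crit} no singularity forms, and $x_*$ stays in $\Omega$, up to any $\hat t<\hat t_*$. This proves \eqref{Q}.

\emph{Step 3: the last moments of the neck.} Fix a small $\kappa>0$, and let $t_3$ be the time at which $\hat t=\hat t_*-\kappa$. Then $r(t_3)^2\sim2m\kappa\eta$. By (H2), $x_*$ can stay in $\Omega$ for at most a further time $C\kappa\eta$. Define $Z$ with $\Gamma=\Gamma(4)$ and $Z_0=(\Gamma+2)r(t_3)$. For $t\ge t_3$ we have $(1-\delta)|s|+r\le Z\le|s|+C\sqrt{\kappa\eta}$, so
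\[
\Phi=\ep+\kappa\eta+\frac{aZ^2}{(1-\delta)^2}+\frac{\kappa Z^4}{\eta}
\]
is a barrier. At $t_3$ it exceeds $q$, by \eqref{Q} for bounded $\hat s$ and by \eqref{quad} for large $|\hat s|$. It also exceeds $q$ at $x_1$. Hence $v_+<\Phi$. So for $t\ge t_3$, while $x_*\in\Omega$,
\begin{equation}\label{upper}
q\le\ep+as^2+C(\delta+\sqrt\kappa)\eta\qquad\text{on }\Omega\cap\{as^2\le|\ep|\},
\end{equation}
where $C$ depends only on $n$, $a$ and $E$.

\emph{Step 4: the case $E<0$.} By \eqref{upper}, $q(x_*,t)<0$ while $x_*\in\Omega$. So $x_*$ cannot meet $x_\delta(t)$, where $q>0$, and the flow must become singular within time $C\kappa\eta$ of $t_3$. Until then it has two minimal hyperspheres $x_-(t)<x_*<x_+(t)$. Put
\[
J(t)=\psi^2(x_-(t),t)-\psi^2(x_+(t),t)=2\int_{x_-}^{x_+}|q|\,ds .
\]
At a minimal hypersphere $(\psi^2)'=2\psi\psi_{ss}-2m$. Since $x_-$ is a maximum of $\psi$ and $x_+$ is a minimum, $J$ is nonincreasing. We bound it above by its value at $t_3$, using \eqref{Q}. We bound it below using \eqref{upper}, noting that the interval on which the right side of \eqref{upper} is negative lies between $x_-$ and $x_+$. Both bounds have the form
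\[
\bigl(1+O(\delta+\sqrt\kappa)\bigr)\cdot2\int(|\ep|-as^2)_+\,ds=\bigl(1+O(\delta+\sqrt\kappa)\bigr)\,\tfrac83\,a^{-1/2}|\ep|^{3/2}.
\]
In particular, the radius of $x_-$ stays away from zero. In a critical flow with two minimal hyperspheres both radii tend to zero, by \eqref{k3}. So the flow lies in $\Nc$. By \eqref{crit} the radius of $x_+$ tends to zero, and $\psi_{\rm bubble}^2=\lim J$. Since $\delta$ and $\kappa$ are arbitrary, this is the formula in (iv).

\emph{Step 5: the case $E>0$.} Take $\kappa<E/3a$. By \eqref{Q}, the two minimal hyperspheres merge and disappear before $t_3$, near $\hat t=\hat t_*-E/2a$, where $\psi^2\sim m\ep/a$. So the flow is immortal by \cite{OW}. The orbit $x_*$ must therefore meet $x_\delta(t)$ within time $C\kappa\eta$ of $t_3$. At that moment, \eqref{upper} and \eqref{cap} give
\[
R(0,t)\ge\bigl(1-O(\delta+\sqrt\kappa)\bigr)\,m^2/\ep^2 .
\]

For the upper bound, let $w=-v_-=q+\Lambda\psi|p|^3$ and $\ep'=\ep-3a\kappa\eta>0$. Let
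\[
U=\bigl\{t_0\le t<t_3,\ s^2<4\max\{T-t,\eta/\theta\}\bigr\}.
\]
We claim that $w>\ep'$ at every point of $\Rbb^n\times[t_0,\infty)$ outside $U$ at which $|p|\le\delta$. This holds at $t=t_0$, where $q\ge c>0$ at such points. It holds on the sides of $U$, where $q\ge a\eta/\theta>\ep$ by \eqref{boot} and \eqref{Q}. It holds on the top of $U$ by \eqref{Q}.

On bounded time intervals the set $\{|p|\le\delta\}$ is compact. So if the claim fails, there is a first point with $w=\ep'$, and $p>0$ there. If $p<\delta$, this point is a local spatial minimum of $w$, which contradicts Lemma \ref{subsol}(iii). If $p=\delta$, then $\psi\le\ep/\delta$ is small, so the point has high curvature and is $x_\delta(t)$. There $w_s<0$ and $p_s<0$, so $w<\ep'$ at nearby points with $p<\delta$. This is again a contradiction, and the claim follows.

Now consider a point of high curvature with $t\ge t_0$. If it lies in $U$, then $R\le C/\kappa\eta=o(\ep^{-2})$. If it lies outside $U$ and $|p|\le\delta$, then $\psi\ge\ep'/2\delta$, so $R\le C\delta^2/\ep^2$. Otherwise it lies in the cap. Then the claim at $x_\delta(t)$, together with (H3), gives
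\[
R\le\bigl(1+O(\delta+\kappa)\bigr)\,m^2/\ep^2 .
\]
Before $t_0$ the curvature is bounded independently of $i$. Since $\delta$ and $\kappa$ are arbitrary, this proves the formulas in (iii).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\noindent\emph{Proof of Statement (i).} By Theorem \ref{tri}, $\hat g\in\Cc$ and $k=3$, which gives the stated rate. Moreover $\hat g\in\Cc_2$.

\medskip
\noindent\emph{Proof of Statement (ii).} Define $\Ec$ by \eqref{Edef}. It is nonzero by Proposition \ref{nonzero}. Choose linear coordinates $\lambda=(\lambda^1,\lambda')$ such that $\Ec(e_1)>0$, where $e_1$ is the first basis vector. Proposition \ref{cross} yields a product neighbourhood of $0$ with the following property. If $\lambda$ is critical and both $\lambda$ and $\lambda+\eta e_1$ lie in the neighbourhood, then $\lambda+\eta e_1$ belongs to $\Ic$ for $\eta>0$ and to $\Nc$ for $\eta<0$.

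This applies in particular to $\lambda=0$. Since $\Ic$ and $\Nc$ are open, every nearby segment parallel to $e_1$ meets both sets. It therefore contains a critical parameter, and by the property above exactly one. So near $0$ the critical parameters form a graph $\lambda^1=\Theta(\lambda')$, with $\Ic$ above it and $\Nc$ below it. The function $\Theta$ is continuous because $\Cc$ is closed.

Let $\lambda_*$ be a point of the graph near $0$. By Proposition \ref{unif}, $g_{\lambda_*}\in\Cc_2$. By Step 1 above, its functional $\Ec_*$ is close to $\Ec$, so $\Ec_*(e_1)>0$. Apply Proposition \ref{cross} with $\lambda_*$ in place of $0$. It shows that when two distinct points of the graph both tend to $\lambda_*$, every limiting direction of the chord between them lies in the kernel of $\Ec_*$. Thus $\Theta$ is strictly differentiable at every point, and so it is $C^1$. The function
\[
\ep(\lambda)=\Ec(e_1)\bigl(\lambda^1-\Theta(\lambda')\bigr)
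\]
has the required properties.

\medskip
\noindent\emph{Proof of Statements (iii) and (iv).} Given a sequence $\lambda\to0$ with $\ep(\lambda)$ of one sign, apply Proposition \ref{cross} with base points $(\Theta(\lambda'),\lambda')$, with $\eta=|\lambda^1-\Theta(\lambda')|$, and with $e=\pm e_1$. \qed

\appendix
\section{A Harnack Inequality for Solutions That Change Sign}

Here we prove Lemma \ref{harnack}. The idea, which comes from the theory of total positivity \cite{Ka}, is to test $W$ against a solution of the adjoint equation that changes sign at the same points.

Let $t_2$ correspond to $\tau$, and put $\rho_2=\rho(t_2)$. Fix nonnegative functions $\chi_0,\dots,\chi_N\in C_c^\infty(-1,1)$ of unit integral, supported in disjoint intervals. For $t\le t_2$, let $\zeta_i$ solve the adjoint problem
\[
-\zeta_t=\zeta_{ss}-(b\zeta)_s+\bigl(V-(m+1)K\bigr)\zeta\quad\text{in }\Omega,\qquad \zeta=0\ \text{ at }x_\delta(t)\text{ and }x_1,
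\]
with $\zeta_i=\rho_2^{-1}\chi_i(s/\rho_2)$ at $t=t_2$. Then $\zeta_i\ge0$. Since $V\le0$, we also have $\int\zeta_i\,ds\le1$ for $t\le t_2$.

Rescale parabolically by $\rho_2$. As $\tau\to\infty$, the equation converges locally smoothly to the backward heat equation on the line. By the $L^1$ bound, interior estimates and the uniqueness of nonnegative solutions of the heat equation, $\zeta_i$ converges locally smoothly to the solution $\zeta_i^\infty$ with terminal value $\chi_i$.

Let $t_1$ correspond to any $\tau_1\in[\tau-3,\tau-\frac12]$. Choose a unit vector $(c_0,\dots,c_N)$ such that $\zeta=\sum c_i\zeta_i$ vanishes at the $N$ zeros of $W(\cdot,t_1)$. The terminal value of $\zeta$ changes sign at most $N$ times. Straighten the boundary of $\Omega$ and apply Theorem \ref{sturm} backward in time. It shows that $\zeta$ has exactly $N$ interior zeros, all simple, at every time in $[t_1,t_2)$, and that $\zeta_s\neq0$ at both ends for $t_1<t<t_2$.

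After replacing $\zeta$ by $-\zeta$ if necessary, we therefore have $W\zeta\ge0$ everywhere at time $t_1$. Moreover $W\zeta\ge0$ near both ends of $\Omega$ for $t_1\le t<t_2$, since $W>0$ there and the sign of $\zeta$ near an end cannot change. Hence
\[
\frac{d}{dt}\int W\zeta\,ds=W\zeta_s\big|_{x_\delta}-W\zeta_s\big|_{x_1}\ge0,
\]
and so
\begin{equation}\label{L1}
\int|W|\,|\zeta|\,ds\,\Big|_{t_1}\le\int W\zeta\,ds\,\Big|_{t_2}\le CM(\tau).
\end{equation}

It remains to remove the weight. The functions $\sum c_i\zeta_i^\infty$, at the times in question, form a compact family of nonzero real analytic functions. On $|y|\le A+1$ they therefore vanish to order at most some $j\ge1$. So for large $\tau$ the function $\tilde\zeta=\rho_2\zeta(\cdot,t_1)$ is bounded in $C^{j+1}$ on that interval and satisfies $\sum_{i\le j}|\partial_y^i\tilde\zeta|\ge c>0$. It follows that the set $\{|\tilde\zeta|<z\}$ has measure at most $Cz^{1/j}$, and hence
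\[
\int_{|y|\le A+1}|\tilde\zeta|^{-1/2j}\,dy\le C .
\]
Put $\vartheta=1/(2j+1)$. By H\"older's inequality and \eqref{L1},
\[
\int_{|y|\le A+1}|u(y,\tau_1)|^\vartheta\,dy\le CM(\tau)^\vartheta\qquad\text{for all }\tau_1\in[\tau-3,\tau-\tfrac12].
\]
The local maximum estimate for solutions of \eqref{ueq} holds with any positive exponent \cite{Li}. It gives $|u|\le C_AM(\tau)$ on $[-A,A]\times[\tau-2,\tau-1]$. \qed

\end{document}
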